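\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathbf W}
\renewcommand{\H}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial_\alpha}

\begin{document}

\title[Quasiperiodic gravity water waves]{Quasiperiodic gravity water waves in two dimensions: rough solutions and the sharp Sobolev threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

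\begin{abstract}
We consider two-dimensional deep gravity water waves whose initial data are quasiperiodic with $d$ basic frequencies. Ifrim, Wilkening and Zhao proved local well-posedness in $\H^s(\T^d)$ for $s>\frac{d+1}2$. We obtain existence, uniqueness and continuous dependence for all $s>\frac d2+\frac16$, in a topology which measures regularity only in the physical direction. For periodic waves this lowers the threshold $s\geq\frac34$ of Ai, Ifrim and Tataru to $s>\frac23$, and allows large data. We also show that the change of topology is necessary when $d\ge2$: the problem is ill-posed in $\H^s(\T^d)$ for $\frac d2<s\le\frac{d+1}2$. The main tools are explicit normal forms and an interaction Morawetz identity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns irrotational gravity waves on a two-dimensional fluid of infinite depth, with data which are quasiperiodic in space. Such a wave is the restriction of a function on the torus $\T^d$ to a dense line. The Cauchy problem was solved by Ifrim, Wilkening and Zhao \cite{IWZ} in Sobolev spaces on the torus, for $s>\frac{d+1}2$. This is half a derivative above scaling, and we ask whether that half derivative is needed.

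It turns out that there are two thresholds. The equations differentiate only along the line, and one sixth of a derivative above scaling is enough to solve them. However, nearby parallel lines are advected with different speeds. When $d\geq2$ and $s\le\frac{d+1}2$, this shear can destroy the Sobolev regularity on the torus instantly.

\subsection{Prior work}
For decaying or periodic waves the scaling index is $s=\frac12$. After Wu's large data theorem \cite{Wu97}, well-posedness was proved for $s>1$ by Alazard, Burq and Zuily \cite{ABZ}, and for $s=1$ by Hunter, Ifrim and Tataru \cite{HIT}. On the line, Strichartz estimates led to $s>\frac{23}{24}$ in \cite{ABZs} and to $s>\frac78$ in Ai's work \cite{Ai}. The best result we know of is that of Ai, Ifrim and Tataru \cite{AIT}. Their balanced cubic energy estimates reach $s\ge\frac34$, for data which are small in a scale invariant norm. They also announce a further gain from Strichartz estimates, which to our knowledge has not appeared. Ifrim, Pineau and Tataru \cite{IPT} have recently come close to scaling, or reached it, for fluids of dimension at least three. They defer the two-dimensional case to later work.

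Nondecaying data in finite depth were treated in \cite{ABZul}, in uniformly local spaces corresponding to $s>1$. We know of no improvement of \cite{IWZ} for quasiperiodic water waves. For model dispersive equations with rough quasiperiodic data, see \cite{Pap,Sch}.

\subsection{The equations in holomorphic coordinates}
Let $H$ be the Hilbert transform, $P=\frac12(I-iH)$ and $\bar P=I-P$. A function is \emph{holomorphic} if its spectrum lies in $(-\infty,0]$. As in \cite{HIT,IWZ}, the unknown is a holomorphic pair $u=(\W,R)$. Here $1+\W$ is the derivative of the conformal parametrization of the surface, and $\bar R$ is the velocity. Put
\[
V=\frac1{1+\W},\quad J=|V|^{-2},\quad b=2\Re P[R\bar V],\quad a=2\Im P[R\bar R_\alpha],\quad g=1+a,
\]
and $D_t=\partial_t+b\pa$. The differentiated water wave system is
\begin{equation}\label{ww}
\W_t+\pa\big(b(1+\W)\big)=\bar R_\alpha,\qquad D_tR=i-igV,
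\end{equation}
which we abbreviate to $u_t=\cF(u)$. In terms of
\[
M=2\Re(\bar VR_\alpha)-b_\alpha,\qquad F=b-\bar RV=2iP\Im(R\bar V),
\]
the first equation gives
\begin{equation}\label{V}
D_tV=J^{-1}R_\alpha-MV,\qquad J_t+(bJ)_\alpha=MJ.
\end{equation}
Since $\pa P|R|^2=\bar RR_\alpha+ia$, the system also has the polynomial form
\begin{equation}\label{poly}
V_t=F_\alpha V-FV_\alpha,\qquad R_t=-FR_\alpha-V\pa P|R|^2+i(1-V).
\end{equation}
Throughout, $f'$ denotes the value of $f$ at $\alpha'$. We recall the formulas
\begin{equation}\label{aM}
a=\frac1{2\pi}\int\frac{|R-R'|^2}{(\alpha-\alpha')^2}\,d\alpha',\qquad
M=\frac1\pi\Im\int\frac{(R-R')(\bar V-\bar V')}{(\alpha-\alpha')^2}\,d\alpha',
\end{equation}
see \cite{Wu97,Wu20}. They can be checked directly on exponentials.

\subsection{The quasiperiodic setting}
Fix $\bk\in\R^d$ with rationally independent entries. The \emph{leaves} of $\T^d$ are the curves $\alpha\mapsto y+\alpha\bk$. On $\T^d$ we set $\pa=\bk\cdot\nabla$, and Fourier multipliers act on $e^{i\la j,y\ra}$ through $\xi=\la j,\bk\ra$, with $\operatorname{sgn}0=0$.

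A pair $u$ is \emph{admissible} if it is continuous, holomorphic and of mean zero, $1+\W$ does not vanish, and $V$ is holomorphic. The last two conditions say that the conformal map has no critical point. By the Neumann series, they are stable under uniformly small holomorphic perturbations. By a solution we always mean a function which is continuous in $(t,y)$ and admissible at each time.

\subsection{Function spaces}
The spaces of \cite{IWZ} are
\[
\H^s=H^s\times H^{s,\frac12},\qquad \|f\|_{H^{s,\sigma}}=\|\la D_\alpha\ra^\sigma f\|_{H^s(\T^d)}.
\]
Let $f=\sum_{\lambda\ge1}f_\lambda$ be the dyadic decomposition in $\xi$. Let $\|f\|_{ul}$ be the supremum of the $L^2(d\alpha)$ norms of $f$ over unit intervals in leaves. Our main space is defined by
\[
\|u\|_{\cL^r}^2=\sum_\lambda\lambda^{2r}[u]_\lambda^2,\qquad [u]_\lambda=\|\W_\lambda\|_{ul}+\lambda^{\frac12}\|R_\lambda\|_{ul}.
\]
It involves no derivative transversal to the leaves. If $d=1$, then $\cL^r=\H^r$.

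Differences are measured in a weaker norm. Fix a nonzero $\chi\in C_c^\infty(-1,1)$ with $\chi\geq0$, and for $2\le p<\infty$ set
\[
\|u\|_{\cE_p}=\Big\|\,\|\chi(\alpha)u(y+\alpha\bk)\|_{H^{-1}_\alpha\times H^{-1/2}_\alpha}\Big\|_{L^p_y(\T^d)}.
\]
Thus $\cE_2=H^{0,-1}\times H^{0,-\frac12}$. These definitions also apply to functions on $\R$ of any period, which correspond to $d=1$.

\subsection{Control parameters}
Given $\frac23<r<1$, we fix
\[
\tfrac23<r_0<r,\qquad \tfrac14<\theta<\min\{r_0-\tfrac5{12},\tfrac3{10}\},\qquad \epsilon=2\theta-\tfrac12 .
\]
Bounds at fixed time depend on $A_r(u)=\|u\|_{\cL^r}+\|V\|_{L^\infty}$, or on $A_{r_0}(u)$. Growth in time is governed by
\[
B(t,\alpha)=1+\sup_{\alpha',\ 0<|h|\le1}\la\alpha-\alpha'\ra^{-\frac15}\left(\frac{|V(\alpha'+h)-V(\alpha')|}{|h|^\theta}+\frac{|R(\alpha'+h)-R(\alpha')|}{|h|^{\theta+\frac12}}\right).
\]
This is a localized version of the parameter $A_{1/4}$ in \cite{AIT}. It has to be localized because distant parts of a nondecaying wave may focus at different times. Note that $B(t,\alpha')\lesssim\la\alpha-\alpha'\ra^{1/5}B(t,\alpha)$.

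\subsection{The main results}
Our first theorem needs neither smallness nor a Diophantine condition.

\begin{theorem}\label{t:main}
Let $\frac23<r<1$ and $K\geq1$. There is $T=T(K,r)>0$ such that the following holds for all $d\geq1$, all $\bk$ and all $0<\delta<1$. Let $u_0\in\cL^r\cap C^\delta(\T^d)$ be admissible, with $A_r(u_0)\le K$.
\begin{enumerate}
\item[(a)] The system \eqref{ww} has a solution
\[
u\in C([0,T];\cL^r)\cap L^\infty(0,T;C^{\delta/26}(\T^d))
\]
with data $u_0$, and $A_r(u(t))\lesssim_K1$. It is unique among solutions which are bounded in $\cL^r$ and in some H\"older space on $\T^d$.
\item[(b)] Let $\tilde u$ be a curve of admissible pairs with $\tilde u(0)=u_0$ and $A_r(\tilde u)\le K$. Assume that it is bounded in some H\"older space and absolutely continuous in $\cE_2$. Then, for $t\le T$,
\[
\|\tilde u(t)-u(t)\|_{\cE_2}\lesssim_K\int_0^t\|\tilde u_t-\cF(\tilde u)\|_{\cE_2}\,dt .
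\]
\item[(c)] On sets of such data which are bounded in $C^\delta$, the map $u_0\mapsto u$ is continuous from $\cL^r$ to $C([0,T];\cL^r)$.
\end{enumerate}
\end{theorem}

By Lemma~\ref{l:trace} and Sobolev embedding, this has the following consequence.

\begin{corollary}
Let $s>\frac d2+\frac16$. Then Theorem~\ref{t:main} applies to all admissible data in $\H^s(\T^d)$, with any $r\in(\frac23,1)$ such that $r\le s-\frac{d-1}2$. In particular, the periodic problem is locally well-posed for large data in $\H^s(\T)$, $\frac23<s<1$, with unconditional uniqueness.
\end{corollary}

For $d\ge2$ we do not claim that these solutions stay in $\H^s$. In general they do not.

\begin{theorem}\label{t:ill}
Let $d\ge2$, $1<s\le\frac{d+1}2$ and $\frac23<r<1$.
\begin{enumerate}
\item[(a)] Let $u_*$ be an admissible trigonometric polynomial, for instance zero. For each sufficiently small $t>0$ there are smooth admissible data $u_0^n\to u_*$ in $\H^s\cap\cL^r$ whose solutions satisfy $\|\W^n(t)\|_{H^s}\to\infty$.
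\item[(b)] Suppose also that $s>\frac d2+\frac16$. For a dense $G_\delta$ set of admissible data in $\H^s$, there is no solution in $L^\infty(0,T;\H^s)$ for any $T>0$.
\end{enumerate}
\end{theorem}

Well-posedness in \cite{IWZ} is understood in the sense of \cite{ITp}, which includes continuous dependence and propagation of smoothness. Smooth solutions agree with those of Theorem~\ref{t:main}. Hence Theorem~\ref{t:ill} and \cite[Theorem 1]{IWZ} together settle the whole subcritical range:
\begin{center}
\emph{For $d\ge2$ and $s>\frac d2$, the system \eqref{ww} is locally well-posed in $\H^s(\T^d)$\\ if and only if $s>\frac{d+1}2$.}
\end{center}
We do not know the optimal $r$ in Theorem~\ref{t:main}. Scaling corresponds to $r=\frac12$, and lossless $L^4L^\infty$ Strichartz estimates, which we do not prove, would suggest $r>\frac58$.

\subsection{Outline of the proof}
We prove all estimates for smooth periodic solutions, uniformly in the period. Section~\ref{s:lp} contains preliminaries. In Section~\ref{s:lin} we show that solutions of the linearized equation grow at the rate $B^2$. We use the variables of Beale, Hou and Lowengrub \cite{BHL} and one explicit correction. The aim of a balanced cubic bound, and the use of modified energies, come from \cite{HIT,AIT}.

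In Section~\ref{s:ee} we reduce each dyadic piece of the solution to a linear differential system. The normal form variables are localized forms of $P|V|^2$ and $P[R\bar V]$. They, and the derivative $J^{-1}\pa$, are suggested by Wu's identities in \cite{Wu20}. An interaction Morawetz identity then controls $B$ in $L^6_t$ and gains $\frac1{12}$ of a derivative. In one dimension this method goes back to Planchon and Vega \cite{PV}; see \cite{IPT} for an advected version for water waves in higher dimensions.

The coefficient bounds used in both sections are proved in Section~\ref{s:ww}. Theorem~\ref{t:main} follows in Sections~\ref{s:reg} and \ref{s:rough} by rational approximation of $\bk$. In Section~\ref{s:ill} we prove Theorem~\ref{t:ill} by placing a short wave on a flow with large deformation, a strategy used by Bourgain and Li \cite{BL} for the Euler equations.

\section{Littlewood--Paley decompositions and holomorphic functions}\label{s:lp}

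Let $\chi_0$ be smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\mu\in2^\Z$, let $P_{\le\mu}$ have symbol $\chi_0(\xi/\mu)$. Let
\[
\Pi_\mu=P(P_{\le\mu}-P_{\le\mu/2}),
\]
and denote its kernel by $\kappa_\mu=\mu\kappa(\mu\,\cdot)$. Thus $f_1=P_{\le1}f$, and $f_\lambda=\Pi_\lambda f+\overline{\Pi_\lambda\bar f}$ for $\lambda\ge2$.

By Bernstein's inequality and the Moser estimate, $A_{r_0}(u)$ controls the norms of
\[
V^{\pm1}\in H^{r_0}\subset C^{r_0-\frac12},\qquad R\in H^{r_0+\frac12}\subset C^{r_0},\qquad R_\alpha\in L^3
\]
on every unit interval of every leaf.

The operator $P$ is bounded on $L^p(\T^d)$ for $1<p<\infty$, uniformly in $\bk$. For rational $\bk$ this is the Riesz theorem on each closed leaf, and the general case follows by a limit. The bound extends to functions with values in a Hilbert space, and therefore to norms of the type $\cE_p$.

\begin{lemma}\label{l:trace}
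If $s>\frac d2$, then $\H^s\subset\cL^{s-\frac{d-1}2}$.
\end{lemma}
\begin{proof}
Let $f^{(m)}$ be the part of $f_\lambda$ with $m\le\la j,\bk\ra<m+1$. The sum of $\la j\ra^{-2s}$ over this slab is $O(\la m\ra^{d-1-2s})$. Hence $\|f^{(m)}\|_{L^\infty}\lesssim\lambda^{\frac{d-1}2-s}\|f^{(m)}\|_{H^s}$. On a leaf, the $f^{(m)}$ become almost orthogonal after multiplication by a Schwartz function with compact spectrum. So $\|f_\lambda\|_{ul}\lesssim\lambda^{\frac{d-1}2-s}\|f_\lambda\|_{H^s}$.
\end{proof}

For functions on $\R$ we write $f=O_w(A)$ if $\|\la\alpha\ra^{-l}f\|_{H^{-l}}\lesssim A$ for some fixed $l$.

\begin{lemma}\label{l:hol}
Let $f_1,f_2$ be bounded and holomorphic, with $f_i=O_w(A_i)$. Then $f_1f_2=O_w(A_1A_2)$. Also, $\|\bar P(\zeta f_1)\|_{H^1}\lesssim A_1$ for each fixed $\zeta\in C_c^\infty$.
\end{lemma}
\begin{proof}
Let $\vartheta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, so that $\hat f_i=\vartheta\hat f_i$. If $\varphi$ is a Schwartz function, so is $\vartheta(\xi_1)\vartheta(\xi_2)\varphi(\xi_1+\xi_2)$. This gives the first claim. The second holds because all Schwartz seminorms of $\vartheta\,\hat\zeta(\xi-\cdot)$ decay rapidly as $\xi\to+\infty$.
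\end{proof}

\section{Energy estimates for the linearized equation}\label{s:lin}

A \emph{trajectory} is a solution of $d\alpha/dt=b(t,\alpha)$. In Sections~\ref{s:lin}--\ref{s:ww}, $u$ is a smooth solution on $[0,T]\times\R$, periodic in $\alpha$, with $T\le1$ and
\begin{equation}\label{boot}
A_{r_0}(u(t))\le K,\qquad \|B(t,\alpha(t))\|_{L^6(0,T)}\le1\quad\text{for every trajectory.}
\end{equation}
Implicit constants may depend on $K$, but not on the period. We have $|M|\lesssim B^2$ by Lemma~\ref{l:coef}. By \eqref{V}, the Jacobian of the flow of $b$ is $J(0)J(t)^{-1}\exp\int_0^t M$, evaluated along trajectories. So the flow is uniformly bi-Lipschitz.

\begin{theorem}\label{t:lin}
Let $\dot u=(\dot\W,\dot R)$ be a smooth holomorphic solution of the linearization of \eqref{ww}, with mean zero and the same period as $u$. Then $\|\dot u(t)\|_{\cE_p}\lesssim_p\|\dot u(0)\|_{\cE_p}$ for $2\le p<\infty$.
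\end{theorem}

\subsection{A reduced system}
Set $\fa=g/J$ and $\fc=iD_tb-\fa$. We first consider smooth real functions $N,\phi$, supported in $[-2,2]$, which solve
\begin{equation}\label{red}
N_t+(bN)_\alpha=|D|\phi+f_1,\qquad D_t\phi=-\fa N+f_2 .
\end{equation}
Define
\[
n=PN,\qquad \psi=P\phi+iP[b\bar n],\qquad E=\int_\R\fa|n|^2\,d\alpha+\||D|^{\frac12}\psi\|_{L^2}^2 .
\]

\begin{proposition}\label{p:red}
We have $E\approx\|(N,\phi)\|_{L^2\times H^{1/2}}^2$ and
\[
\Big|\frac{dE}{dt}\Big|\lesssim B(t,0)^2E+E^{\frac12}\|(f_1,f_2)\|_{L^2\times H^{1/2}}.
\]
\end{proposition}
\begin{proof}
For periodic $f$ we have $P[f\bar n]=\sum_\mu P[\Pi_\mu f\cdot\bar n]$, where the summand has spectrum in $[-2\mu,0]$. Hence
\begin{equation}\label{hankel}
\|P[f\bar n]\|_{\dot H^\sigma}\lesssim\sum_{\mu\in2^\Z}\mu^\sigma\|\Pi_\mu f\cdot\bar n\|_{L^2},\qquad\sigma>0 .
\end{equation}
By Lemma~\ref{l:coef}(iii) this gives $\|P[b\bar n]\|_{\dot H^{1/2}}\lesssim\|n\|_{L^2}$. Coercivity follows, since $\fa\approx1$ and $\phi$ has fixed compact support.

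We next compute the equations for $n$ and $\psi$. Projecting the first equation in \eqref{red} gives
\[
n_t+(bn)_\alpha=|D|\psi+\pa\bar P[bn]+Pf_1 .
\]
For the second, note that $\psi+\bar\psi=\phi+\frac12[H,b]N$. Differentiating the kernel of the commutator, we find
\[
D_t[H,b]N=[H,D_tb]N+[H,b]\big(N_t+(bN)_\alpha\big)+2\mathcal KN,
\]
where
\[
\mathcal KN=\frac1{2\pi}\int\frac{(b-b')^2}{(\alpha-\alpha')^2}N'\,d\alpha'.
\]
We apply $P$, and use the identities
\[
\tfrac12P[H,f]h=iP[f\bar Ph],\qquad PD_t\bar\psi=P[b\bar\psi_\alpha],\qquad \bar\psi=\bar P\phi-i\bar P[bn].
\]
The two terms $P[b\,\pa\bar P\phi]$ cancel, and we are left with
\[
PD_t\psi=-P[\fa n]+\mathcal R+iP[b\bar Pf_1]+Pf_2,
\]
\[
\mathcal R=P[\fc\bar n]+iP\big[b\,\pa\bar P[bn]\big]+P\mathcal KN .
\]
Since $|D|\psi=i\psi_\alpha$, the term $b\psi_\alpha$ does not contribute to $dE/dt$. The contributions of $f_1$ and $f_2$ are bounded as claimed. The remaining terms in $dE/dt$ are
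\begin{equation}\label{dE}
\int(D_t\fa-b_\alpha\fa)|n|^2+2\Re\int P[\fa\bar n]\,\pa\bar P[bn]+2\Re\int\mathcal R\,|D|\bar\psi .
\end{equation}

Write $B=B(t,0)$. For $|\alpha|\geq3$ we have $|n|\lesssim|\alpha|^{-1}\|N\|_{L^2}$. Therefore $\|\la\alpha\ra^{2/5}n\|_{L^2}\lesssim\|N\|_{L^2}$, which absorbs the growth of two factors $B(t,\alpha)$.

The first integral in \eqref{dE} is $O(B^2E)$, because $D_t\fa-b_\alpha\fa=J^{-1}D_ta-M\fa$. By \eqref{hankel}, Lemma~\ref{l:coef}(iii) and $\theta>\frac14$,
\[
\|P[\fa\bar n]\|_{\dot H^{1/4}}+\|P[b\bar n]\|_{\dot H^{3/4}}\lesssim B\|N\|_{L^2},\qquad
\|P[\fc\bar n]\|_{\dot H^{1/2}}\lesssim B^2\|N\|_{L^2}.
\]
This handles the second integral and the first term of $\mathcal R$.

The second term of $\mathcal R$ equals
\[
i\sum_{\mu,\mu'}P\Big[\Pi_\mu b\cdot\pa\bar PP_{\le4\min(\mu,\mu')}\big(\overline{\Pi_{\mu'}b}\,n\big)\Big].
\]
The inner multiplier has norm $O(\min(\mu,\mu'))$ on $L^2$ with the $A_2$ weight $\la\alpha\ra^{2/5}$. Since $\mu^{1/2}\min(\mu,\mu')\le(\mu\mu')^{3/4}$, the sum is $O(B^2\|N\|_{L^2})$ in $\dot H^{1/2}$.

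Finally, split $\mathcal K$ smoothly into dyadic pieces $\mathcal K_\ell$ with $|\alpha-\alpha'|\approx\ell\le1$, and a far part. By Lemma~\ref{l:coef}(i), the far part is $O(\|N\|_{L^2})$ in $H^1$. The same lemma and Schur's test give
\[
\|\mathcal K_\ell N(\cdot+h)-\mathcal K_\ell N\|_{L^2}\lesssim B^2\ell^{2\theta}\min(1,|h|/\ell)^{\frac12+\theta}\|N\|_{L^2}.
\]
Thus $\|\mathcal K_\ell N\|_{\dot H^{1/2}}\lesssim B^2\ell^{\epsilon}\|N\|_{L^2}$, which is summable in $\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lin}}
Let $\dot F$ and $G=2P\Re(\bar R\dot R)$ be the variations of $F$ and $P|R|^2$. Put
\[
e(t,y)=\|\chi(\cdot-y)\dot u\|_{H^{-1}\times H^{-1/2}},\qquad
e^*=\la y\ra^{-2}*\big(e+\|\chi(\cdot-y)(\dot F,G)\|_{H^{-1}}\big).
\]
We claim that, with norms taken over a period,
\begin{equation}\label{estar}
\|e^*(t)\|_{L^p}\lesssim\|e(t)\|_{L^p}.
\end{equation}
By holomorphy, $\dot V=-V^2\dot\W$ satisfies $\dot V_\lambda=-(V^2P_{\le4\lambda}\dot\W)_\lambda$. So $\dot\W$ controls $\dot V$ in $H^{-1}$ with any polynomial weight. Locally, $R$ is a multiplier on $H^{-1}$ and $V$ is a multiplier on $H^{-1/2}$. Now \eqref{estar} follows from the $L^p$ bound for $P$.

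Fix a trajectory, and translate at each time so that it becomes $\alpha=0$. This subtracts a function of $t$ from $b$ and $F$, which does not affect Proposition~\ref{p:red}. Afterwards $|b|+|F|\lesssim\la\alpha\ra$. We write $e(t)$ and $e^*(t)$ for the values at the origin.

Define periodic holomorphic functions $w,q,\rho$ by
\[
w_\alpha=\dot\W,\qquad q_\alpha=\dot R/V+R\dot\W,\qquad\rho=q-Rw,\qquad\int\chi w=\int\chi\rho=0 .
\]
Then $\dot R=V(\rho_\alpha+R_\alpha w)$. Choose a real $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Since $L^3\cdot L^2\subset H^{-1/2}$ locally, we have for $L\geq1$
\begin{equation}\label{prim}
e\lesssim\|\zeta(w,\rho)\|_{L^2\times H^{1/2}},\qquad \|(w,\rho)\|_{(L^2\times H^{1/2})(-L,L)}\lesssim L^Ce^* .
\end{equation}

By \eqref{poly}, we have $\W_t+\pa(F/V)=0$ and $(R/V)_t+\pa(FR/V+P|R|^2)=i\W$. We linearize these equations and integrate in $\alpha$. For some functions $c_1(t),c_2(t)$ this gives
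\begin{equation}\label{wrho}
\begin{aligned}
w_t+Fw_\alpha&=-\dot F/V+c_1,\\
\rho_t+F\rho_\alpha&=V(ig+\bar RR_\alpha)w-G+c_2-Rc_1 .
\end{aligned}
\end{equation}
The factor $ig+\bar RR_\alpha=i+\pa P|R|^2$ is holomorphic and $O_w(1)$. So Lemma~\ref{l:hol} applies to all the products in \eqref{wrho}. Testing against $\chi$ gives $|c_1|+|c_2|\lesssim e^*$. It follows that $\rho_t$ and $(Vw)_t$ are $O_w(e^*)$, and hence
\begin{equation}\label{anti}
\|\bar P(\zeta\rho)(t)\|_{H^1}+\|\bar P(\zeta Vw)(t)\|_{H^1}\lesssim\min\Big\{e^*(t),\ e^*(0)+\int_0^te^*\Big\}.
\end{equation}

We now pass to real variables. The first equation in \eqref{wrho} can be written as $D_tw=\overline{\dot R}-\dot b/V+c_1$, with $\dot b$ real. Also $(1/\bar V)_t+(b/\bar V)_\alpha=R_\alpha$, and $\Re G=\Re(\bar R\dot R)$. Therefore $N_0=\Im(w/\bar V)=J\Im(Vw)$ and $\Re\rho$ satisfy
\[
\partial_tN_0+(bN_0)_\alpha=-\Im\rho_\alpha+\Im(c_1/\bar V),\qquad D_t\Re\rho=-\fa N_0+\Re(c_2-Rc_1).
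\]
Every $f\in L^2$ obeys
\begin{equation}\label{re}
f=2P\Re f+2i\Im\bar Pf .
\end{equation}
Taking $f=\zeta\rho$, we see that $(N,\phi)=\zeta(N_0,\Re\rho)$ solves \eqref{red} with
\begin{align*}
f_1&=\zeta_\alpha(bN_0+\Im\rho)+\zeta\Im(c_1/\bar V)-2\pa\Im\bar P(\zeta\rho),\\
f_2&=b\zeta_\alpha\Re\rho+\zeta\Re(c_2-Rc_1).
\end{align*}
These sources are $O(e^*)$ in $L^2\times H^{1/2}$. Proposition~\ref{p:red} and \eqref{boot} now bound $(N,\phi)$. From \eqref{re} and \eqref{anti} we recover $\zeta\rho$ and $-i\zeta Vw$. By \eqref{prim},
\[
e(t)\lesssim e^*(0)+\int_0^te^*
\]
along every trajectory. We take the $L^p$ norm in the starting point. Since the flow is bi-Lipschitz, \eqref{estar} and Gronwall's inequality finish the proof. \qed

\section{Energy and dispersive estimates for the full equation}\label{s:ee}

In this section the space variable is $x=\int_0^\alpha J$, which is bi-Lipschitz in $\alpha$, and all multipliers act in $x$. By \eqref{V}, we have $D_t=\partial_t+v\partial_x$ with $v_x=M$, and
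\begin{equation}\label{xsys}
D_tV=R_x-MV,\qquad D_tR=i-igV .
\end{equation}
Let $[u]^*_\lambda=\|V_\lambda\|_{ul}+\lambda^{1/2}\|R_\lambda\|_{ul}$, computed in this variable.

\begin{theorem}\label{t:ee}
Assume \eqref{boot}, with $T$ small depending on $K$.
\begin{enumerate}
\item[(a)] If $r_0\le m<1$ and $[u(t)]^*_\lambda\le K'\lambda^{-m}$ for all $t$ and $\lambda$, then
\[
[u(t)]^*_\lambda\lesssim_{K',m}\lambda^{-m-\epsilon}+\sup_\mu\min\Big(\frac\mu\lambda,\frac\lambda\mu\Big)^2[u(0)]^*_\mu .
\]
\item[(b)] There is $c>0$ such that $\|B(t,\alpha(t))\|_{L^6(0,T)}\lesssim T^c$ for every trajectory.
\end{enumerate}
\end{theorem}

\subsection{The normal form}
Fix a dyadic $\lambda\ge10^3$ and write $\Pi=\Pi_\lambda$. Let $S$ be convolution with $\lambda\kappa^0(\lambda\,\cdot)$, where $\kappa^0\geq0$ is a Schwartz function with integral one and spectrum in $[-\frac1{100},\frac1{100}]$. Define
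\[
\Gamma(f,h)=\Pi(fh)-Sf\cdot\Pi h,\qquad X=\Gamma(V,\bar V),\qquad Y=\Gamma(R,\bar V),\qquad\gamma=Sg\geq1 .
\]

Errors will be measured by local oscillations. With $\sigma_V=\frac13$ and $\sigma_R=\frac56$, set for $f\in\{V,R\}$
\[
\omega_f(x,\ell)^4=\ell^{4\sigma_f-1}\iint_{[x-\ell,x+\ell]^2}\frac{|f(x')-f(x'')|^4}{|x'-x''|^{1+4\sigma_f}}\,dx'dx'',
\]
\[
\Omega_f(x)=\sup_{\ell\geq1/\lambda}(\lambda\ell)^{-0.99}\omega_f(x,\ell),\qquad \Omega=\Omega_V+\lambda^{\frac12}\Omega_R .
\]
Let $\Pi^1$ be defined like $\Pi$, with $\partial_z(z\kappa)$ in place of $\kappa$. Put
\[
\mathrm{Err}_f=\lambda\Omega_V\Omega_R\Omega_f+B^2\big(\Omega_V\Omega_f+|\Pi f|+|\Pi^1f|\big).
\]

\begin{lemma}\label{l:nf}
For $f\in\{V,R\}$ we have the pointwise bound
\begin{equation}\label{equiv}
|\Gamma(f,\bar V)-\bar V\Pi f|+|\Pi\bar f|\lesssim\Omega_V\Omega_f .
\end{equation}
Moreover, $|D_tX-Y_x|\lesssim\mathrm{Err}_V$ and $|D_tY+i\gamma X|\lesssim\mathrm{Err}_R$.
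\end{lemma}
\begin{proof}
We work at a fixed point $x$ and use Lemma~\ref{l:loc} throughout. For any function $f$, write $f_0=Sf(x)$, which is a constant, and $\tilde f=f-f_0$. At $x$ we have $\Gamma(f,h)=\Pi(\tilde fh)$. Freezing $\bar V$ gives the first bound in \eqref{equiv}.

Holomorphy enters as follows. Let $z=\lambda(x-x')$ and $z_1=\lambda J(x)(\alpha-\alpha')$. These are comparable and have the same sign. Also $|dz_1/dz-1|\lesssim\la z\ra\Omega_V$. Hence $\varphi(z)=\kappa(z)-\kappa(z_1)$ satisfies $|\varphi|+|\varphi_z|\lesssim_l\Omega_V\la z\ra^{-l}$ for every $l$. If $\Xi$ is antiholomorphic in $\alpha$, then $\int\kappa(z_1)\Xi\,d\alpha'=0$. Since $d\alpha'=dx'/J$, we obtain
\begin{equation}\label{gain}
\Pi(\Xi/J)(x)=\int\varphi(z)\,(\Xi/J)(x')\,dz .
\end{equation}
Taking $\Xi=\overline{\tilde f}$ and freezing $J$ on the left gives the second bound in \eqref{equiv}.

We next commute $D_t$ with $\Gamma$. The commutator $[D_t,\Pi]$ annihilates constants and has kernel
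\[
\lambda\Big(\lambda\kappa_z(z)\int_{x'}^xM+\kappa(z)M(x')\Big).
\]
Writing $M=M_0+\tilde M$, we see that at $x$
\[
[D_t,\Pi]h=M_0\Pi^1h+O\big(\lambda\Omega_V\Omega_R\sup\la z\ra^{-1}|h(x')|\big),\qquad |M_0|\lesssim B^2 .
\]
The same argument applies to $[D_t,S]$. Therefore
\[
D_t\Gamma(f,\bar V)-\Gamma(D_tf,\bar V)-\Gamma(f,D_t\bar V)=[D_t,\Pi](\tilde f\bar V)-[D_t,S]\tilde f\cdot\Pi\bar V=O(\mathrm{Err}_f).
\]

Now we substitute \eqref{xsys}. The terms containing $M$ or $g$ are
\begin{align*}
\Gamma(f,M\bar V)&=M_0\Gamma(f,\bar V)+\Pi(\tilde f\tilde M\bar V)=O(\mathrm{Err}_f),\\
\Gamma(MV,\bar V)&=M_0X+\Pi(\tilde M/J)-S(\tilde MV)\Pi\bar V=\Pi(\tilde M/J)+O(\mathrm{Err}_V),\\
\Gamma(gV,\bar V)&=\gamma X+\Pi(\tilde a/J)-S(\tilde aV)\Pi\bar V=\gamma X+\Pi(\tilde a/J)+O(\mathrm{Err}_R).
\end{align*}
Since $Y_x=\Gamma(R_x,\bar V)+\Gamma(R,\bar V_x)$ and $\Gamma(1,\cdot)=0$, we arrive at
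\begin{align*}
D_tX-Y_x&=\Pi(\Xi_1/J)+O(\mathrm{Err}_V),&\Xi_1&=\tilde V\bar R_\alpha-\tilde R\bar V_\alpha-\tilde M,\\
D_tY+i\gamma X&=\Pi(\Xi_2/J)+O(\mathrm{Err}_R),&\Xi_2&=\tilde R\bar R_\alpha-i\tilde a .
\end{align*}
Both $\Xi_1$ and $\Xi_2$ are antiholomorphic, because
\[
V\bar R_\alpha-R\bar V_\alpha-M=\bar F_\alpha,\qquad R\bar R_\alpha-ia=\pa\bar P|R|^2 .
\]
By \eqref{gain} and Lemma~\ref{l:loc}(ii),(iii), they contribute $O(\lambda\Omega_V^2\Omega_R)$ and $O(\lambda\Omega_V\Omega_R^2)$ respectively.
\end{proof}

\subsection{An interaction Morawetz estimate}
Let $\|f\|_{q,p}$ be the supremum, over trajectories $x(t)$, of the norms of $f$ in $L^q_tL^p(|x-x(t)|\le1)$. Since the flow is bi-Lipschitz, these norms are stable under convolution with Schwartz kernels at scales at most one.

Put $D_t^0=\partial_t+(Sv)\partial_x$. Lemma~\ref{l:coef}(ii) and the formula for $[D_t,S]$ give
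\begin{equation}\label{smooth}
\lambda|v-Sv|+|SM|+|D^0_t\gamma|\lesssim B^2 .
\end{equation}
By \eqref{boot}, we also have $\|B^2f\|_{1,2}\lesssim T^{2/3}\|f\|_{\infty,2}$.

\begin{lemma}\label{l:mor}
Let $X,Y$ be any smooth periodic functions with spectrum in $[-3\lambda,-\lambda/3]$ such that
\[
D^0_tX=Y_x+f_1,\qquad D_t^0Y=-i\gamma X+f_2 .
\]
Set $U=|X|+\lambda^{1/2}|Y|$ and $f=|f_1|+\lambda^{1/2}|f_2|$. If $T$ is small, then
\[
\|U\|_{\infty,2}+\lambda^{-\frac5{12}}\|U\|_{6,\infty}\lesssim\|U(0)\|_{ul}+\|f\|_{1,2}.
\]
\end{lemma}
\begin{proof}
Multiply $X$ and $Y$ by $\eta(x-x(t))$, where $x(t)$ is a trajectory and $\eta$ is a Schwartz function with spectrum in $[-1,1]$ and $|\eta|\geq1$ on $[-1,1]$. The new pair solves a system of the same form. By \eqref{smooth}, its source has size
\[
\|f\|_{1,2}+T^{2/3}\|U\|_{\infty,2}
\]
in $L^1L^2(\R)$. By the decay of $\eta$, the same is true of $B^2(U+\lambda^{-1/2}|Y_x|)$ for the new pair. The pair and its source have frequency $\approx\lambda$, so Bernstein's inequality applies to them.

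For the new pair, write
\[
\bar YX=\pi_1+i\pi_2,\qquad \fe=\gamma|X|^2-\Im(\bar YY_x).
\]
Up to terms containing a source, $SM$ or $D_t^0\gamma$, direct differentiation gives
\begin{equation}\label{laws}
\begin{aligned}
D^0_t\fe&=\partial_x(\gamma\pi_1),& D^0_t\pi_1&=\tfrac12\partial_x|Y|^2,\\
D^0_t\pi_2&=2\gamma|X|^2-\fe,\qquad& D^0_t|Y|^2&=2\gamma\pi_2 .
\end{aligned}
\end{equation}
Since $Y$ has negative frequencies, $\int\fe\approx\|U\|_{L^2}^2$. We integrate the first identity, take the supremum over trajectories, and absorb the term with $T^{2/3}$. This proves the bound for $\|U\|_{\infty,2}$.

Now normalize $\|U\|_{\infty,2}+\|f\|_{1,2}=1$. For the localized pair,
\[
\|\fe\|_{L^1}+\lambda^{\frac12}\|\bar YX\|_{L^1}+\|Y\|_{L^\infty}\lesssim1 .
\]
Hence the functional
\[
I=\int|Y|^2\pi_2\,dx-2\iint_{x<y}\fe(x)\pi_1(y)\,dx\,dy
\]
is $O(\lambda^{-1/2})$. By the same bounds, the terms omitted from \eqref{laws} contribute $O(\lambda^{-1/2})$ to $dI/dt$ in $L^1_t$. The two transport fluxes in the double integral cancel. What remains of $dI/dt$ is
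\[
\int\big(2\gamma\pi_2^2+2\gamma|XY|^2-\fe|Y|^2\big)-\int\big(2\gamma\pi_1^2-\fe|Y|^2\big)=4\int\gamma\pi_2^2 .
\]
Returning to the original pair, we have shown that
\begin{equation}\label{pi2}
\|\Im(\bar YX)\|_{2,2}\lesssim\lambda^{-\frac14}.
\end{equation}

By \eqref{smooth}, the pair $(X^1,Y^1)=\lambda^{-1/2}(iY_x,\gamma X)$ solves a system of the same form, with the same bounds and a slightly larger spectrum. We apply \eqref{pi2} to it and to $(X+X^1,Y+Y^1)$. The cross term is
\[
\Im(\bar YX^1+\bar Y^1X)=\tfrac12\lambda^{-\frac12}\partial_x|Y|^2 ,
\]
so $\|\partial_x|Y|^2\|_{2,2}\lesssim\lambda^{1/4}$. On an interval of length two,
\[
\|h\|_{L^\infty}^3\lesssim\|h\|_{L^1}\|h_x\|_{L^2}^2+\|h\|_{L^1}^3 .
\]
With $h=|Y|^2$ this yields $\|Y\|_{6,\infty}^6\lesssim\lambda^{-1/2}$, that is, $\lambda^{1/2}\|Y\|_{6,\infty}\lesssim\lambda^{5/12}$. The same argument, started from $(X^1,Y^1)$, bounds $X$.
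\end{proof}

\subsection{Proof of Theorem~\ref{t:ee}}
Let $Z_\lambda=\sup_t[u(t)]_\lambda^*$. We apply Lemma~\ref{l:mor} to the normal form variables. By \eqref{smooth}, replacing $D_t$ by $D^0_t$ costs $T^{2/3}\|U\|_{\infty,2}$, which is absorbed. Lemmas~\ref{l:nf} and \ref{l:int} then give
\begin{equation}\label{Z}
Z_\lambda+\lambda^{-\frac5{12}}\|U\|_{6,\infty}\le C_K[u(0)]^*_\lambda+C_{K,K',m}\lambda^{-m-\epsilon}+C_KT^{\frac23}(Z_{\lambda/2}+Z_\lambda+Z_{2\lambda}).
\end{equation}
For $\lambda<10^3$ this bound on $Z_\lambda$ is trivial. Divide by the right side of (a) and take the supremum over $\lambda$, which is finite because $u$ is smooth. For small $T$ the last term is absorbed, and (a) follows.

By Lemma~\ref{l:cv}, the hypothesis of (a) holds with $m=r_0$ and $K'\lesssim1$. Hence \eqref{Z}, \eqref{equiv} and Lemma~\ref{l:int} give
\[
\|(V_\lambda,\lambda^{\frac12}R_\lambda)\|_{6,\infty}\lesssim\lambda^{\frac5{12}-r_0}+\lambda^{-\frac13}.
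\]
The left side is also $O(T^{1/6})$. By the choice of $\theta$, the local $C^\theta\times C^{\theta+1/2}$ norm of $(V,R)$ along any trajectory is $O(T^c)$ in $L^6_t$. We cover the line by intervals centered on equally spaced trajectories. Since $\sum_j\la j\ra^{-6/5}<\infty$, part (b) follows. \qed

\section{Bounds for the water wave coefficients}\label{s:ww}

The estimates in this section hold at fixed time. They use only the first condition in \eqref{boot}.

\begin{lemma}\label{l:coef}
In the variable $\alpha$, with $B=B(t,\alpha)$ and $h=\alpha-\alpha'$, the following hold.
\begin{enumerate}
\item[(i)] $\|b_\alpha\|_{ul}\lesssim1$ and $|b-b'|\lesssim\log(2+|h|)$. If $|h|\le1$, then $|b-b'|\lesssim\min(|h|^{r_0},B|h|^{\frac12+\theta})$.
\item[(ii)] $0\le a\lesssim1$ and $|M|+|D_ta|\lesssim B^2$.
\item[(iii)] For $\mu\le1$, the functions $\Pi_\mu b$, $\Pi_\mu\fa$ and $\Pi_\mu\fc$ are $O(1)$. For $\mu\ge1$,
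\[
|\Pi_\mu b|\lesssim\min(\mu^{-r_0},B\mu^{-\frac12-\theta}),\qquad|\Pi_\mu\fa|\lesssim B\mu^{-\theta},\qquad|\Pi_\mu\fc|\lesssim B^2\mu^{-2\theta}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\bar V$ has nonnegative spectrum,
\[
\Pi_\mu b=\Pi_\mu[R\bar V]=\Pi_\mu[\bar V(1-P_{\le\mu/8})R].
\]
This gives the bounds for $\Pi_\mu b$, and also $\|\Pi_\mu b\|_{ul}\lesssim\mu^{-r_0-1/2}$ for $\mu\geq1$. As $b$ is real, (i) follows by summation.

The bounds for $a$ and $M$ follow from \eqref{aM}, since $r_0>\frac12$ and $\theta>\frac14$. For $\mu\geq1$,
\[
\Pi_\mu a=-i\sum_{\lambda\gtrsim\mu}\Pi_\mu[R_\lambda P_{\le4\lambda}\bar R_\alpha]=O(\mu^{1-2r_0}).
\]
So $a$ is bounded in $C^{1/3}\subset C^\theta$. This proves the bound for $\fa$. It also shows that $D_tR=i-igV$ has local $C^\theta$ norm $O(B)$. Differentiating \eqref{aM} gives
\[
D_ta=\frac1\pi\Re\int\frac{(\bar R-\bar R')(D_tR-(D_tR)')}{h^2}\,d\alpha'+\frac1{2\pi}\int\frac{|R-R'|^2}{h^2}\Big(b_\alpha'-2\frac{b-b'}h\Big)d\alpha'.
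\]
The first integral is estimated like $M$. In the second, the first factor is $O(B^2|h|^{2\theta-1})$ for $|h|\le1$, which is square integrable. The second factor is uniformly locally in $L^2$. This proves (ii).

For $\fc$, we apply $D_t$ to $\Pi_\mu b=\int\kappa_\mu(h)(R'-R)\bar V'\,d\alpha'$. We use $\Pi_\mu[\bar VD_tR]=-i\Pi_\mu\fa$ and $D_t\bar V=\bar V(b_\alpha-\bar VR_\alpha)$. The result is
\begin{align*}
-i\Pi_\mu\fc={}&\int(\partial\kappa_\mu)(h)\Big(\tfrac12(b-b')^2+(b-b')(R'-R)\bar V'\Big)d\alpha'\\
&+\int\kappa_\mu(h)(R'-R)\big(2\bar V'b'_\alpha-(\bar V')^2R'_\alpha\big)\,d\alpha'.
\end{align*}
For $\mu\le1$, both lines are $O(1)$ by (i). For $\mu\ge1$, the first line is $O(B^2\mu^{-2\theta})$.

In the second line, replace $\bar V'$ by $\bar V$. This leaves Young integrals of two $C^{1/2+\theta}$ functions at scale $\mu^{-1}$, which are $O(B^2\mu^{-2\theta})$. In the error, the increments of $R$ and $V$ contribute $B^2\mu^{-1/2-2\theta}$. The averages of $|b_\alpha|+|R_\alpha|$ at scale $\mu^{-1}$ are $O(\mu^{1/2})$ by Cauchy--Schwarz. So the error obeys the same bound.
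\end{proof}

The remaining lemmas use the variable $x$ and the notation of Section~\ref{s:ee}.

\begin{lemma}\label{l:loc}
Fix $x$, and let $z=\lambda(x-x')$ and $\tilde f=f-Sf(x)$. Suppose that $|\varphi|+|\varphi_z|\le\la z\ra^{-10}$. With $\Omega_V$ and $\Omega_R$ evaluated at $x$, we have:
\begin{enumerate}
\item[(i)] $|\tilde f(x')|\lesssim\la z\ra\Omega_f$ for $f\in\{V,R\}$;
\item[(ii)] $|\int\varphi\tilde f\,\bar h_x\,dz|\lesssim\lambda\Omega_f\Omega_h$ for $f,h\in\{V,R\}$, not both equal to $V$;
\item[(iii)] $\int|\varphi\tilde M|\,dz\lesssim\lambda\Omega_V\Omega_R$ and $\int|\varphi\tilde a|\,dz\lesssim\lambda\Omega_R^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The quantity $\omega_f(x,\ell)$ is the $W^{\sigma_f,4}$ seminorm of $f$ after $[x-\ell,x+\ell]$ is rescaled to $[-1,1]$. On that interval, $W^{1/3,4}\subset L^\infty\cap H^{1/4}$ and $W^{5/6,4}\subset H^{3/4}$. This gives (i). Part (ii) follows from a dyadic partition in $z$ and the inequality
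\[
\Big|\int f_1\,\partial f_2\Big|\lesssim\|f_1\|_{\dot H^\sigma}\|f_2\|_{\dot H^{1-\sigma}},\qquad \sigma\in\{\tfrac14,\tfrac34\}.
\]

For (iii), let $f=V$ in the case of $M$, and $f=R$ in the case of $a$. Let $Q$ be the interval of radius $\ell\geq1/\lambda$ centered at $x$. In \eqref{aM}, the integral over $2Q$ has average size
\[
O\big(\ell^{-1}\omega_R(x,2\ell)\,\omega_f(x,2\ell)\big)
\]
on $Q$, by Cauchy--Schwarz with the $H^{3/4}$ and $H^{1/4}$ seminorms. The integral over a dyadic shell of outer radius $\ell'\geq4\ell$ oscillates on $Q$ by at most a constant times
\[
\frac{\omega_R(x,\ell)\omega_f(x,\ell')+\omega_R(x,\ell')\omega_f(x,\ell)}{\ell'}+\frac{\ell\,\omega_R(x,\ell')\omega_f(x,\ell')}{\ell'^2}.
\]
This is summable in $\ell'$, because $0.99<1$. So the mean oscillation on $Q$ is $O((\lambda\ell)\lambda\Omega_R\Omega_f)$. Summing over dyadic $\ell$ proves (iii).
\end{proof}

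\begin{lemma}\label{l:int}
Suppose that $[u]^*_\mu\lesssim\mu^{-m}$ for all $\mu$, where $r_0\le m<1$. Then on each unit interval, with $B$ evaluated at its center,
\[
\|\Omega\|_{L^\infty}\lesssim\lambda^{-\frac16},\qquad\|\Omega\,\Omega_V\|_{L^2}\lesssim\lambda^{-m-\frac16},\qquad\lambda^{\frac12}\|\Omega^2\Omega_V\|_{L^2}\lesssim B^2\lambda^{-m-\epsilon}.
\]
\end{lemma}
\begin{proof}
Let $p\ge4$, $\sigma_f<\beta<0.99$ and $A\geq1$. Suppose that $\|f(\cdot+h)-f\|_{L^p}\le A|h|^\beta$ on a fixed larger interval. Minkowski's inequality gives $\|\omega_f(\cdot,\ell)\|_{L^p}\lesssim A\ell^\beta$ for $\ell\le1$. For $\ell\geq1$ we have $\omega_f\lesssim\ell^{\sigma_f}$. Hence $\|\Omega_f\|_{L^p}\lesssim A\lambda^{-\beta}$.

Combined with Bernstein's inequality, this yields
\[
\|\Omega_V\|_{L^4}\lesssim\lambda^{\frac14-m},\qquad\|\Omega\|_{L^4}\lesssim\lambda^{-\frac5{12}}.
\]
The first two claims follow, since $\Omega$ varies by a bounded factor on intervals of length $1/\lambda$.

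We also have $|V_\mu|+\mu^{1/2}|R_\mu|\lesssim B\mu^{-\theta}$. Interpolating this with the $L^2$ bound instead, we get
\[
\|\Omega_V\|_{L^4}\lesssim B^{\frac12}\lambda^{-\frac{m+\theta}2},\qquad\|\Omega\|_{L^8}\lesssim B^{\frac34}\lambda^{-\frac{m+3\theta}4}.
\]
The exponents are allowed because $\frac13<\frac{m+3\theta}4<0.49$. H\"older's inequality gives the last claim.
\end{proof}

\begin{lemma}\label{l:cv}
Let $\frac12<m_1\le m_2<1$. Suppose that $d_1\geq1$, that $\lambda^{m_1}d_\lambda$ is nonincreasing, and that $\lambda^{m_2}d_\lambda$ is nondecreasing. Then $[u]_\lambda\lesssim d_\lambda$ for all $\lambda$ if and only if $[u]^*_\lambda\lesssim d_\lambda$ for all $\lambda$.
\end{lemma}
\begin{proof}
Let $o_\lambda(f)^2$ be the supremum, over unit intervals $Q$, of
\[
\lambda\int_Q\int_{|x-x'|<1/\lambda}|f(x)-f(x')|^2\,dx'dx .
\]
By the characterization of Besov spaces through differences, the two conditions are equivalent to
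\[
o_\lambda(\W)+\lambda^{-\frac12}o_\lambda(R_\alpha)\lesssim d_\lambda\qquad\text{and}\qquad o_\lambda(V)+\lambda^{-\frac12}o_\lambda(R_x)\lesssim d_\lambda
\]
respectively. Such bounds are invariant under bi-Lipschitz changes of variable, and $|V-V'|\approx|\W-\W'|$. Finally, $R_\alpha=JR_x$ and $\|R_\alpha\|_{ul}\lesssim1$. By Bernstein's inequality, either condition bounds the increments of $J^{\pm1}$ at scale $1/\lambda$ by $\lambda^{1/2}d_\lambda$.
\end{proof}

\section{Uniform bounds for regular solutions}\label{s:reg}

We use the periodic case of \cite[Theorem 1]{HIT}, in the following form. Smooth periodic admissible data generate a unique smooth local solution. It can be continued as long as $\|u\|_{H^1\times H^{3/2}}+\|V\|_{L^\infty}$ stays bounded.

The flow is differentiable along smooth families of smooth data. Indeed, by interpolation between the difference bounds and the higher order bounds of \cite{HIT}, a change of size $h$ in the data changes the solution by $O(|h|^{3/4})$ in every $C^l$. So the difference solves the linearized equation up to an error $O(|h|^{3/2})$.

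With $\epsilon_1=\frac12\min(\epsilon,1-r)$, we associate to $u_0$ the frequency envelope (see \cite{ITp})
\[
c_\lambda=\lambda^{-\epsilon_1}+\sup_\mu\min\Big(\frac\mu\lambda,\frac\lambda\mu\Big)^{\epsilon_1}\mu^r[u_0]_\mu .
\]
The map $u_0\mapsto(c_\lambda)$ is Lipschitz from $\cL^r$ to $\ell^2$.

\begin{proposition}\label{p:reg}
Let $u_0$ be smooth, periodic and admissible, with $A_r(u_0)\le K$. Then the solution is smooth on an interval $[0,T]$ which depends only on $K$ and $r$. It satisfies \eqref{boot} with $K+2$ in place of $K$, and
\begin{equation}\label{env}
[u(t)]_\lambda\lesssim_K c_\lambda\lambda^{-r}.
\end{equation}
\end{proposition}
\begin{proof}
Assume \eqref{boot} with $K+2$ on a short interval. By Lemma~\ref{l:cv},
\[
[u_0]^*_\lambda\lesssim c_\lambda\lambda^{-r},\qquad [u(t)]^*_\lambda\lesssim\lambda^{-r_0}.
\]
Each application of Theorem~\ref{t:ee}(a) raises the second exponent by $\epsilon$, until it reaches $r$. One more application, followed by Lemma~\ref{l:cv}, gives \eqref{env}.

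In the frame of any trajectory we have $u_t=O_w(1)$. So $u_\lambda$ changes by $O(\lambda^CT)$ near that trajectory. By \eqref{env}, the high frequencies are uniformly small in $\cL^{r_0}$ and in $L^\infty$. Hence $A_{r_0}(u(t))\le K+1$ if $T$ is small. Theorem~\ref{t:ee}(b) improves the second bound in \eqref{boot} to $\frac12$. By continuity, \eqref{boot} and \eqref{env} hold for $t\le T$ as long as the solution is smooth.

Since $u_0$ is smooth, the iteration can be continued until $m+\epsilon>1$, with constants which now depend on $u_0$. This bounds $V_x$ in $L^2$ and $R_x$ in $H^{1/2}$ over a period. The same then holds for $\W_\alpha=-JV_x/V^2$ and $R_\alpha=JR_x$. So the solution continues up to time $T$.
\end{proof}

\section{Rough solutions as limits of periodic solutions}\label{s:rough}

Here we prove Theorem~\ref{t:main}, with the time $T$ given by Proposition~\ref{p:reg} for $K+3$.

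We will use the following continuity property of $\cF$. Suppose that $u_n\to u$ uniformly, that $\bk_n\to\bk$, and that $A_r(u_n)$, computed with $\bk_n$, is bounded. The entries of $\bk$ are rationally independent, so the operators $P$ converge strongly on each $L^p(\T^d)$, $1<p<\infty$. Thus $F_n\to F$ in these spaces. By interpolation, $\pa R_n\to\pa R$ in $L^{5/2}$. Using \eqref{ww} and \eqref{poly}, we conclude that $\cF_{\bk_n}(u_n)\to\cF(u)$ as distributions, and in $\cE_2$ if $\bk_n=\bk$.

\medskip
\emph{Existence.} Let $u_0^n$ be the Fej\'er means of $u_0$. They converge uniformly, and they do not increase $[u_0]_\lambda$ or the $C^\delta$ norm. For large $n$ they are admissible, with $A_r\le K+1$.

Fix such an $n$, and let $\bk'$ be rational and close to $\bk$. The finitely many modes of $u_0^n$ satisfy $\la j,\bk'\ra<0$. The function
\[
1+\sum_j\widehat{\W_0^n}(j)\,e^{i\la j,y\ra+\tau\la j,\bk'\ra}
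\]
has no zero for $(y,\tau)\in\T^d\times[0,\infty]$ when $\bk'=\bk$. By compactness, the same holds for nearby $\bk'$. So $u^n_0$ restricts to admissible periodic data on every leaf of $\bk'$, with $A_r\le K+2$. Solving on each leaf defines $u(t)=\mathcal S_{\bk'}(t)u^n_0$ on $[0,T]\times\T^d$.

For small $h\in\R^d$, the segment joining $u_0^n$ to $u_0^n(\cdot+h)$ consists of admissible data with $A_r\le K+3$. We integrate Theorem~\ref{t:lin} along this segment and over the leaves. By translation invariance,
\[
\|u(t,\cdot+h)-u(t)\|_{\cE_p}\lesssim|h|^\delta .
\]
Take $p=2d/\delta$. Then $P_{\le\lambda}u(t)$ has size $O(\lambda^2)$ in $B^\delta_{p,\infty}(\T^d)\subset C^{\delta/2}$. By \eqref{env}, $\|u-P_{\le\lambda}u\|_{L^\infty}\lesssim\lambda^{-1/6}$. Optimizing in $\lambda$ bounds $u(t)$ in $C^{\delta/26}$, uniformly in $n$ and $\bk'$.

The time derivatives are bounded in $H^{-1}(\T^d)$, so these functions form a precompact family in $C([0,T]\times\T^d)$. Along subsequences, we let first $\bk'\to\bk$ and then $n\to\infty$. The limit is admissible, solves \eqref{ww}, and satisfies \eqref{env} and the H\"older bound. Each $u_\lambda$ is continuous in time with values in $L^\infty$. By \eqref{env}, $u\in C([0,T];\cL^r)$.

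\medskip
\emph{Stability and uniqueness.} Let $\tilde u$ be as in (b), and let $\tilde u^n$ be its Fej\'er means. For large $n$ and $\bk'$ close to $\bk$, the construction above applies to all the data $\tilde u^n(\tau)$. We have
\[
\frac d{d\tau}\mathcal S_{\bk'}(t-\tau)\tilde u^n(\tau)=D\mathcal S_{\bk'}(t-\tau)\big[\partial_\tau\tilde u^n-\cF_{\bk'}(\tilde u^n)\big].
\]
By Theorem~\ref{t:lin},
\[
\|\tilde u^n(t)-\mathcal S_{\bk'}(t)u_0^n\|_{\cE_2}\lesssim\int_0^t\|\partial_\tau\tilde u^n-\cF_{\bk'}(\tilde u^n)\|_{\cE_2}\,d\tau .
\]
The same two limits give (b). For a solution in the uniqueness class, $\tilde u_t=\cF(\tilde u)$ is bounded in $\cE_2$. Uniqueness follows from (b), applied with a larger $K$ on successive short intervals.

\medskip
\emph{Continuous dependence.} Consider data which converge in $\cL^r$ and are bounded in $C^\delta$. By compactness and uniqueness, the solutions converge uniformly. Their frequency envelopes converge in $\ell^2$. So \eqref{env} upgrades the convergence to $C([0,T];\cL^r)$. \qed

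\section{Loss of Sobolev regularity on the torus}\label{s:ill}

Here we prove Theorem~\ref{t:ill}. Implicit constants may depend on $u_*$, $\bk$, $r$ and $s$. Unless we say otherwise, they do not depend on $n$.

\subsection{A background with large shear}
Fix a unit vector $\mathbf e\perp\bk$; this is where we need $d\geq2$. For a large constant $C_0$, let
\[
\Sigma_l=\big\{j\in\Z^d:\ C_0\le-\la j,\bk\ra\le C_0+2\sqrt d\,|\bk|,\ \ |j-2^l\mathbf e|\le2^{l-2}\big\}.
\]
These sets are disjoint, and $\#\Sigma_l\approx2^{l(d-1)}$ for large $l$. Put
\[
\zeta_n=\sum_{l=n}^{n^2}\frac{2^{-ld}}l\sum_{j\in\Sigma_l}e^{i\la j,y\ra},\qquad L=\log n .
\]
Then
\[
\|\zeta_n\|^2_{H^{\frac{d+1}2,\frac12}}\lesssim\frac1n,\qquad\sum_j|\hat\zeta_n(j)|\lesssim2^{-n},\qquad\sum_j\la j,\mathbf e\ra\hat\zeta_n(j)\approx\sum_j|j|\,|\hat\zeta_n(j)|\approx L .
\]

Consider the data $(\W_*,R_*+\omega\zeta_n)$, where $|\omega|=1$. They converge to $u_*$ in $\H^s\cap\cL^r$. If $C_0$ is large, then
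\[
\big|P[e^{i\la j,y\ra}\bar V_*](0)-\bar V_*(0)\big|\le\tfrac12|V_*(0)|\qquad\text{for all }j\in\Sigma_l .
\]
So we can choose $\omega$ such that $|\partial_{\mathbf e}b(0,0)|\gtrsim L$ for large $n$.

To control the corresponding solution $u$, we use the Banach algebra norms
\[
\|f\|_\sigma=\sum_j|\hat f(j)|\,e^{\sigma|\la j,\bk\ra|}\,(1+|j|/L)\,e^{2^{-n^2}|j|}.
\]
Since $V_*$ is real analytic, the data for $(V,R)$ are bounded in $\|\cdot\|_{\sigma_0}$ for some $\sigma_0>0$, uniformly for large $n$. On bounded sets, the right side of \eqref{poly} is Lipschitz from $\|\cdot\|_\sigma$ to $\|\cdot\|_{\sigma'}$, with constant $C/(\sigma-\sigma')$. These are the hypotheses of the abstract Cauchy--Kowalevski theorem \cite{Nis}. It gives a solution which is bounded in $\|\cdot\|_{\sigma_0/2}$ on a time interval independent of $n$.

This solution is analytic on $\T^d$, and is admissible on a possibly shorter fixed interval. For $i\le1$ and each $l$,
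\begin{equation}\label{bg}
|\partial_t^i\pa^l(V,R,b,a)|\lesssim_l1,\qquad|\nabla\partial_t^i\pa^lb|\lesssim_lL .
\end{equation}

Fix $j_0\in\Z^d$ with $\la j_0,\bk\ra<0$, and solve $D_t\varphi=0$ with $\varphi(0,y)=\la j_0,y\ra$. Then $-\varphi_\alpha\approx1$ and
\[
D_t\partial_{\mathbf e}\varphi=-\varphi_\alpha\partial_{\mathbf e}b,\qquad |D_t^2\partial_{\mathbf e}\varphi|\lesssim L .
\]
Along the trajectory starting from the origin, it follows that
\[
|\partial_{\mathbf e}\varphi|\geq cLt-CLt^2-C .
\]
Fix a small $t_1>0$. For large $n$, there is then a ball in $\T^d$ on which $|\partial_{\mathbf e}\varphi(t_1)|\gtrsim Lt_1$. Let $f$ solve $D_tf=0$, where $f(t_1)$ is smooth, supported in this ball and normalized in $L^2$. The divergence of $b\bk$ is $b_\alpha$, so $\|f(t)\|_{L^2}\approx1$ on $[0,t_1]$.

\subsection{A short wave on this background}
Let $\tau=(\fa|\varphi_\alpha|)^{1/2}$, and solve $D_t\varphi_1=\tau$ with $\varphi_1(0)=0$. For a large integer $\lambda$ and $\varepsilon=L^{-1/2}$, set
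\[
\Theta=\lambda\varphi+\lambda^{\frac12}\varphi_1,\qquad\dot\W=\varepsilon\lambda^{-s}fe^{i\Theta},\qquad\dot R=\lambda^{-\frac12}\frac{gV^2}\tau\dot\W .
\]
Let $\tilde u=u+P^\sharp(\dot\W,\dot R)$, where $P^\sharp$ projects to $\la j,\bk\ra<0$. From now on, $O(\cdot)$ and $o(\cdot)$ refer to $\lambda\to\infty$ with $n$ fixed. The constants $C$ remain independent of $n$.

Since $\varphi_\alpha<0$, integration by parts in $\alpha$ shows that
\[
(1-P^\sharp)(he^{il\Theta})=O(\lambda^{-\infty})\quad\text{in }C^\infty(\T^d)
\]
for smooth $h$ and integers $l\ge1$. So the projection in $\tilde u$ has a negligible effect. Moreover, $\tilde u-u\to0$ in $\cL^r$, uniformly in time. Thus $\tilde u$ is admissible for large $\lambda$, and $A_r(\tilde u)\le C$.

We use tildes for the coefficients associated with $\tilde u$. The difference $\tilde V-V$ is a power series in $P^\sharp\dot\W$ without constant term. Hence $P[R\,\overline{(\tilde V-V)}]$ is negligible, and so is $P[R\,\overline{\dot R_\alpha}]$. In $L^2(\T^d)$ we therefore have
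\[
\tilde b=b+2\Re(\bar V\dot R)+O(\lambda^{-2s-\frac12}),\qquad\tilde a=a+2\Im(\dot R\bar R_\alpha)+O(\lambda^{-2s}).
\]
We substitute these in \eqref{ww}. Up to an error $O(\lambda^{-2s})$ in $\cE_2$, the two components of $\tilde u_t-\cF(\tilde u)$ are
\[
\dot\W_t+\pa\big(b\dot\W+\bar V\dot R/V\big),\qquad D_t\dot R+2\Re(\bar VR_\alpha)\dot R-igV^2\dot\W .
\]
The leading terms cancel, because $D_t\Theta=\lambda^{1/2}\tau$ and $\tau^2=-\fa\varphi_\alpha$. What remains has the form
\[
\varepsilon\lambda^{-s}\big(h_1f+O(\lambda^{-\frac12})\big)e^{i\Theta},\qquad\varepsilon\lambda^{-s-\frac12}h_2f\,e^{i\Theta}.
\]
The amplitudes are smooth, and $|h_1|+|h_2|\le C$ by \eqref{bg}. Derivatives of $f$ appear only in the term $O(\lambda^{-1/2})$. Since $s>1$ and $|\varphi_\alpha|\approx1$,
\[
\|\tilde u_t-\cF(\tilde u)\|_{\cE_2}\le(C\varepsilon+o(1))\lambda^{-1-s}.
\]

Let $u^\lambda$ be the solution with data $\tilde u(0)$. Theorem~\ref{t:main}(b) gives
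\[
\|\W^\lambda(t_1)-\tilde\W(t_1)\|_{H^{0,-1}}\le(C\varepsilon t_1+o(1))\lambda^{-1-s}.
\]
We test against $\Psi=fe^{i\Theta}|_{t=t_1}$. For large $\lambda$,
\[
\|\Psi\|_{H^{0,1}}\le C\lambda,\qquad\|\Psi\|_{H^{-s}}\le C(\lambda Lt_1)^{-s}.
\]
The second bound follows for integer $s$ by integrating by parts in the direction $\mathbf e$, and in general by interpolation.

The smooth background contributes $O(\lambda^{-\infty})$ to the pairing with $\Psi$. Hence
\[
|\la\W^\lambda(t_1),\Psi\ra|\geq\varepsilon\lambda^{-s}(1-Ct_1-o(1)).
\]
If $Ct_1\le\frac12$ and $\lambda$ is large, we conclude that
\[
\|\W^\lambda(t_1)\|_{H^s}\gtrsim\varepsilon(Lt_1)^s=t_1^s(\log n)^{s-\frac12}.
\]
At time zero, $\Theta=\lambda\la j_0,y\ra$, so $\|\tilde u(0)-u(0)\|_{\H^s}\le C\varepsilon+o(1)$. Choosing $\lambda=\lambda(n)$ large enough proves part (a).

\subsection{Nonexistence for generic data}
Choose $r\in(\frac23,1)$ with $r\le s-\frac{d-1}2$. The admissible data form an open subset of a closed subspace of $\H^s$, and hence a Baire space.

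Let $\mathcal U_l$ be the set of admissible data for which there are $K>A_r(u_0)$ and $t\le\min(1/l,T(K,r))$ such that $\|u(t)\|_{\H^s}>l$. This set is open, by Theorem~\ref{t:main}(c) and lower semicontinuity of the $\H^s$ norm. It is dense by part (a). So $\bigcap_l\mathcal U_l$ is a dense $G_\delta$ set.

Suppose that data in this set had a solution in $L^\infty(0,T;\H^s)$. By continuity in time, its $\H^s$ bound would hold at every $t\le T$. By uniqueness, it would agree with the solution of Theorem~\ref{t:main}. This contradicts membership in $\mathcal U_l$ for large $l$, and proves part (b). \qed

\end{document}
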